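\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\def\Spec{{\rm Spec}}
\def\Frac{{\rm Frac}}
\def\Gal{{\rm Gal}}
\def\Nr{{\rm Nr}}
\def\Tr{{\rm Tr}}
\def\sh{{\rm sh}}
\def\mult{{\rm mult}}
\def\bfP{{\bf P}}
\def\bfZ{{\bf Z}}
\def\bfN{{\bf N}}
\def\bfD{{\bf D}}
\def\calB{{\mathcal B}}
\def\calK{{\mathcal K}}
\def\calM{{\mathcal M}}
\def\ol{\overline}

\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}

\begin{document}

\title{Simultaneous inseparable local uniformization of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Temkin proved that a valuation of a function field $K$ can be uniformized after a finite purely inseparable extension $L/K$. For valuations of height one he also obtained toroidal models of finitely many finite extensions of $K$ at once. We show that over an algebraically closed field $[L:K]$ can be bounded in terms of the dimension and the degree of these extensions. The bound is independent of the characteristic, the valuation, the model to be dominated and the depth of the wild ramification.
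\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $K$ be a function field of positive characteristic with a valuation ring $K^\circ$. By \cite[Th. 1.3.2]{Tem1}, any affine model of $K^\circ$ has a refinement whose normalization in a finite purely inseparable extension $L/K$ is smooth at the center of the valuation. In height one this is deduced from a stronger, simultaneous statement \cite[Th. 4.1.1]{Tem1}: a single model of $K$ can be chosen so that its normalizations in several given extensions $LK_i$ are all toroidal.

In that proof one passes to the perfection of the base of a curve fibration and then descends to an unspecified finite level. Thus nothing is known about the size of $L$, which could grow with the model and with the conductors of the extensions $K_i/K$. Our aim is to bound it uniformly in both theorems.

\subsection{Known results}
(i) {\it Uniformization.} Threefolds can be desingularized in any characteristic \cite{CP}. Resolution in large characteristic is the subject of the recent report \cite{PS}. Resolution in general has been announced in \cite{Hu} and \cite{Ti}. We use none of these works.

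(ii) {\it Uniformization after an extension.} Besides \cite{Tem1}, there are the alterations of \cite{dJ}, the Galois extensions of \cite{KK} and the $p$-alterations of \cite{Tem2}. These results control the kind of the extension but not its degree.

(iii) {\it Simultaneous uniformization.} By \cite{Abh1} one cannot expect all the normalizations to be smooth, so toric singularities must be allowed. In characteristic zero the problem is treated by means of local monomialization \cite{Cut1}, which fails in positive characteristic already for surfaces \cite{Cut2}.

\subsection{The main results}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and valuations are trivial on $k$. An {\em affine model} of $K^\circ$ is the spectrum of a finitely generated $k$-subalgebra of $K^\circ$ with fraction field $K$, and $\Nr_L$ denotes normalization in $L$. A pair $(Y,D)$ is {\em log smooth of simplicial shape} at a point if, \'etale-locally there, it is a simplicial toric variety with its boundary.

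\begin{theor}\label{simulth}
For any $n$ and $N$ there is a number $C(n,N)$ with the following property. Let $K/k$ be finitely generated of transcendence degree $n$, let $K^\circ$ be a valuation ring of $K$ of height at most one, let $X$ be an affine model of $K^\circ$ and $0\neq f\in K^\circ$. Let $K_1,\dots,K_m$ be finite extensions of the valued field $K$ which embed in one normal extension of $K$ of degree at most $N$. Then there exist a purely inseparable extension $L/K$ with
$$[L:K]\le C(n,N),$$
an affine model $X'$ refining $X$ and a Cartier divisor $D'\subset X'$ whose support contains the zeros of $f$, such that the following holds. Each $X_i=\Nr_{LK_i}(X')$, with the preimage of $D'$, is log smooth of simplicial shape at the center of the valuation of $LK_i$, and $X_1$ is smooth at its center.
\end{theor}

\begin{theor}\label{heightth}
For any $n$ there is a number $C(n)$ with the following property. Let $K/k$ be finitely generated of transcendence degree at most $n$, and let $X$ be an affine model of a valuation ring $K^\circ$ of any height. Then there exist a purely inseparable extension $L/K$ of degree at most $C(n)$ and an affine model $X'$ refining $X$ such that $\Nr_L(X')$ is smooth at the center of the valuation.
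\end{theor}

The Riemann--Zariski space is quasi-compact, so we also obtain the following.

\begin{cor}
For any integral $k$-variety $X$ of dimension $n$ there are finitely many dominant morphisms $Y_i\to X$ from smooth integral varieties such that each $k(Y_i)/k(X)$ is purely inseparable of degree at most $C(n)$ and each valuation centered on $X$ is centered on some $Y_i$.
\end{cor}

\begin{rem}
(i) The optimal statement would be Theorem \ref{simulth} with $L=K$ and in any height. We do not prove this. One does get $L=K$ when $p$ exceeds the bound, but we claim no priority for uniformization in large characteristic, cf. \cite{PS}.

(ii) Over an arbitrary ground field the theorems hold after a finite extension of constants. Unlike in \cite{Tem1}, we do not show that this extension can be taken purely inseparable.
\end{rem}

\subsection{Overview}
As in \cite{dJ} and \cite{Tem1}, we fiber by curves and use induction on the dimension, carrying along a Galois extension $M/K$. We construct a toric chart of a larger Galois extension on which each wild automorphism moves one coordinate much more than all the others. In \S\ref{chartsec} we show that all quotients of such a chart are toric. The prototype of this result is the regularity criterion of Kir\'aly and L\"utkebohmert \cite{KL}.

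In \S\ref{fibsec} we find a fibration whose fiber through the center has bounded singularities. We use Albanese's method of projecting from bad points \cite{Alb}, as developed by Artin and Abhyankar \cite{Abh2}, keeping track of sectional genera as well as of the degree. We also need a bounded form of Epp's theorem \cite{Epp} for generic lines. That generic curves detect wild ramification is a known principle, see \cite{Sa}.

In \S\ref{curvesec} we show that, after a bounded extension of the base, a wild automorphism moves the fiber coordinate either by a monomial or by an amount controlled by its action on the base. Extracting $q$-th roots on the base changes the latter and not the former. So the pigeonhole principle gives a bounded $q$ which separates the two. This is done in \S\ref{proofsec}.

The word {\em bounded} means bounded in terms of $n$ and $N$ only. Until \S\ref{heightsec} we fix an algebraic closure $\ol K$ with a real valuation $|\ |$, and all function fields are subfields of $\ol K$.

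\section{Toric charts and their quotients}\label{chartsec}

\subsection{Strict henselizations}
For a normal subring $A\subset\ol K^\circ$ let $A^\sh\subset\ol K^\circ$ be its strict henselization at the center of the valuation. Let $M/L$ be a finite Galois extension and let $A\subset L^\circ$ be normal with fraction field $L$. Then $A_M:=\Nr_M(A)^\sh$ is the integral closure of $A^\sh$ in $M\cdot\Frac(A^\sh)$.

The inertia group $G_A\subset\Gal(M/L)$ of the center acts faithfully on $A_M$ and trivially on its residue field. For an intermediate field $E$, the ring $A_E$ is the ring of invariants of $G_A\cap\Gal(M/E)$. When $A$ grows, $G_A$ decreases and the actions are compatible. We say that $R$ is an {\em $M/L$-ring} if $R=A_M$ for $A=R\cap L$, and then we write $G(R)=G_A$.

\begin{lem}\label{ringlem}
Let $R=S^\sh$ for a normal ring $S\subset\ol K^\circ$, and set $A=R\cap L$. Assume that $\Frac(A)=L$, $M\subset\Frac(R)$, $S\subset M\cdot\Frac(A^\sh)$ and $R$ is integral over $A^\sh$. Then $R$ is an $M/L$-ring.
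\end{lem}
\begin{proof}
We have $A_M\subset R$ since $R$ is normal. Conversely, $A_M$ contains $S$ and is strictly henselian, so it contains $R$.
\end{proof}

\subsection{Charts}
Let $y=(y_1,\dots,y_n)$ be a transcendence basis of $\ol K$ over $k$, and let $r$ be the rank of the group generated by the $|y_i|$. Set $Q_y=\{a\in\bfZ^n:|y^a|\le1\}$. A {\em cone} is a finitely generated saturated submonoid $Q\subset Q_y$ which generates $\bfZ^n$ and contains all $a$ with $|y^a|=1$. The monoid $Q_y$ is a filtered union of cones isomorphic to $\bfN^r\times\bfZ^{n-r}$, see \cite[Th. A.2.1]{Tem1}. Put
$$R_Q(y)=k[y^a:a\in Q]^\sh,\qquad R=R(y)=\bigcup_QR_Q(y).$$

A {\em monomial} is an element of $y^aR^\times$ with $a\in\bfZ^n$. Monomials are totally ordered by divisibility according to their absolute values. Since $R$ is a union of regular local rings $R_Q$, a divisor in $R$ of a monomial is a monomial. Let $J\subset R$ be the ideal generated by the monomials of absolute value less than one. Then $R/J$ is a strict henselization of a torus of dimension $n-r$.

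\begin{defin}
By {\em $L$-parameters} of $R$ we mean monomials $t_1,\dots,t_r\in L$ with multiplicatively independent absolute values, together with $s_1,\dots,s_{n-r}\in R\cap L$ such that $R/J$ is finite over $k[s]^\sh$. We call $y$ a {\em chart} of $M/L$ if $R(y)$ is an $M/L$-ring and has $L$-parameters.
\end{defin}

\begin{lem}\label{parlem}
Assume that $R$ has $L$-parameters. For each large enough simplicial cone $Q$ there are Laurent monomials $t'_1,\dots,t'_r$ in the $t_i$ such that $R_Q$ is finite over $k[t',s]^\sh$ and $t'_1\cdots t'_r$ vanishes exactly on the toric boundary. In particular, $R$ is integral over $(R\cap L)^\sh$.
\end{lem}
\begin{proof}
For large $Q$ we have $s_j\in R_Q$ and $t_i\in y^{a_i}R_Q^\times$. Choose the $t'_i$ with exponents on the extremal rays of $Q$. Their common zero set is the closed orbit, on which $s$ is quasi-finite. So $(t',s)$ is quasi-finite at the center.
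\end{proof}

For an automorphism $g$ of $R$ set $\phi_i(g)=g(y_i)/y_i-1$.

\begin{defin}\label{sepdef}
Let $\lambda\ge2$ be an integer. Let a finite group $G$ act faithfully on $R(y)$ and trivially on its residue field. The action is {\em $\lambda$-separated} if

(i) $g(y_i)/y_i\in k^\times(1+J)$ for all $g$ and $i$;

(ii) whenever $g\neq1$ and all $\phi_i(g)$ lie in $J$, there is an $i$, called the {\em index} of $g$, such that $\phi_i(g)$ is a monomial and $\phi_j(g)\in\phi_i(g)^\lambda R$ for all $j\ne i$.

A chart is $\lambda$-separated if the action of $G(R)$ is.
\end{defin}

\subsection{Rings of invariants}

\begin{lem}\label{isoglem}
Let $e_1,\dots,e_n$ be powers of $p$ and $y'_i\in y_i^{e_i}(1+J)$. Then $R$ is integral over its subring $R'=R(y')$, and $R=\sum_{0\le a_i<e_i}y^aI_a$, where $I_a$ is the $R'$-module generated by the $y'^b$ with $|y^ay'^b|\le1$. In particular, $R'=R$ if all $e_i$ equal one.
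\end{lem}
\begin{proof}
Take $Q$ so large that $y'_i/y_i^{e_i}\in1+J_Q$, where $J_Q\subset R_Q$ is the ideal of the closed orbit. Let $Q'$ be the corresponding cone for $y'$. Then $R_{Q'}(y')\subset R_Q$, the preimage of the closed orbit is the closed orbit, and the map of orbits is a purely inseparable isogeny. Hence the extension is finite. Let $S$ be the submodule generated by the elements $y^ay'^b$ whose exponent lies in $Q$. For each such element $m$ we have $mR_Q\subset S+mJ_Q$. Thus $R_Q=S+J_Q^l$ for all $l$, and $R_Q=S$.
\end{proof}

Assume that (i) holds, and let $P\subset G$ be the normal subgroup of all $g$ with $\phi_i(g)\in J$ for each $i$. It is the Sylow $p$-subgroup. Indeed, $G/P$ embeds in $(k^\times)^n$. If $g\in P$ has order prime to $p$, then averaging yields $g$-invariant elements $y'_i\in y_i(1+J)$, so $g=1$ by the lemma.

\begin{prop}\label{quotprop}
Assume that the action is $\lambda$-separated with $\lambda\ge4|G|^2$. Then for each subgroup $H\subset G$ one has $R^H=R(y^H)$, where $y^H$ consists of $n$ monomials of $R$ with linearly independent exponents.
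\end{prop}
\begin{proof}
Step 1. {\it If $H\subset P$ and $\lambda\ge4|H|^2$, then the claim holds with $y^H_i\in y_i^{e_i}(1+J)$.} We use induction on $|H|$. Let $I(g)$ be the ideal generated by the $\phi_i(g)$. Then $g$ acts trivially modulo $I(g)$ on the monoid algebra, hence on $R$. So $I(g)$ is generated by all $g(m)/m-1$ with $m$ a monomial. The ideals $I(g)$ are $G$-stable and totally ordered, and $I(gh)\subset I(g)+I(h)$. Therefore the $g\neq1$ with the smallest $I(g)$ form, together with $1$, a normal subgroup of $H$. Choose in it a central element $\sigma$ of order $p$. We may assume that its index is $1$, and we set $\epsilon=\phi_1(\sigma)$.

For $0<l<p$ the element $\phi_1(\sigma^l)$ generates $\epsilon R$. Hence
$$\theta=y_1^{p-1}\Big/\prod_{l=1}^{p-1}(y_1-\sigma^ly_1)$$
lies in $\epsilon^{1-p}R$, and its trace under $\langle\sigma\rangle$ is $1$ by Euler's formula. Set $y'_1=\prod_l\sigma^ly_1$ and $y'_i=\Tr(\theta y_i)$ for $i>1$. These elements are invariant, and $y'_i\in y_i(1+\epsilon^{\lambda-p}R)$ for $i>1$. By Lemma \ref{isoglem}, $R$ has degree at most $p$ over the normal ring $R'=R(y')\subset R^\sigma$. Thus $R'=R^\sigma$, and the sum in that lemma is direct.

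It remains to show that the action of $H/\langle\sigma\rangle$ on $R'$ is $\lambda'$-separated for $\lambda'=\lfloor\lambda/p\rfloor-1\ge4(|H|/p)^2$. Fix a non-trivial coset, with corresponding elements $\phi'_i\in R'$. Note that an element of $R'$ which divides a monomial in $R$ is a monomial of $R'$.

Suppose first that the coset contains an element $g$ of index $i>1$, and put $\eta=\phi_i(g)$. Since $\eta$ divides $\epsilon$, the element $\phi'_i$ generates $\eta R$ and the other $\phi'_j$ lie in $\eta^{\lambda-p}R$, as needed.

Otherwise all elements of the coset have index $1$. Choose one, $g$, with the smallest ideal $I(g)=\eta R$. Then $\phi'_j\in\eta^{\lambda-p}R$ for $j>1$. Write $\prod_l(T-\sigma^ly_1)=\sum_ib_iT^i$. We have $(b_i/y'_1)y_1^i\in R$, so by the direct sum decomposition $b_i$ is an $R'$-combination of monomials in $y'$ lying in $y_1^{p-i}R$. Hence
$$\prod_l(gy_1-\sigma^ly_1)=\sum_i(b_i-gb_i)(gy_1)^i\in y_1^p\cdot(\phi'_1,\dots,\phi'_n)R.$$
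The left hand side divides $y_1^p\eta^p$. Since $\lambda>2p$, it follows that $\phi'_1$ divides $\eta^p$. So $\phi'_1$ is a monomial and its $\lambda'$-th power divides the other $\phi'_j$.

Step 2. {\it The general case.} Apply Step 1 to $H\cap P$. The group $H/(H\cap P)$ has order prime to $p$, and its action on $R^{H\cap P}$ satisfies (i). By averaging and Lemma \ref{isoglem} we can make the coordinates eigenvectors. Then a basis of the group of their invariant Laurent monomials is the required $y^H$.
\end{proof}

\section{A fibration with bounded singularities}\label{fibsec}
In this section and the next one, $M/K$ is a Galois extension of degree at most $N$, the valuation of $K$ is non-trivial, and $f_1,\dots,f_l\in K^\times$ are given.

\subsection{Albanese's method}
Assume that $n\ge2$. A finite dimensional $k$-subspace $V\subset K$ is {\em birational} if its ratios generate $K$. It then defines a projective model $X_V\subset\bfP(V)$, of degree $d(V)$. Let $\Delta_V\subset X_V$ be the union of the prime divisors which are centers of divisorial valuations where some $f_i$ has a zero or a pole, and let $\beta(V)$ be its degree.

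By Bertini's theorem, $n-1$ general elements of $V$ cut out an irreducible and generically reduced curve on $X_V$, and likewise on $\Nr_M(X_V)$. Denote the geometric genera of these curves by $g_K(V)$ and $g_M(V)$. For a closed point $x\in X_V$, let $V_x\subset V$ be the hyperplane of sections vanishing at $x$.

\begin{lem}\label{alblem}
There are a bounded $\mu$ and a birational $V$ such that, for each closed point $x\in X_V$, the space $V_x$ is birational and the numbers $\mult_xX_V$, $\mult_x\Delta_V$, $g_K(V)-g_K(V_x)$ and $g_M(V)-g_M(V_x)$ are at most $\mu$.
\end{lem}
\begin{proof}
Assume that $V$ and $V_x$ are birational. Then $d(V_x)=d(V)-\mult_xX_V$. The genera do not increase on passing to $V_x$, by specialization. The blow up of $x$ maps birationally onto $X_{V_x}$. Each component of $\Delta_{V_x}$ is the image of an exceptional divisor or of the strict transform of a component of $\Delta_V$. Hence
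$$\beta(V_x)\le\beta(V)-\mult_x\Delta_V+\mult_xX_V.$$
So for $\Phi=2d+\beta+g_K+g_M\ge0$, the drop $\Phi(V)-\Phi(V_x)$ bounds all four numbers.

Fix a birational $W$ of dimension $n+2$. Let $W^m$ be the span of the $m$-fold products, and let $h=d(W)m^n/n!+O(m^{n-1})$ be its dimension. On a projective variety of degree $d$, a general complete intersection of $n-1$ hypersurfaces of degree $m$ has arithmetic genus $(n-1)dm^n/2+O(m^{n-1})$. Also $\beta(W^m)=O(m^{n-1})$. Thus $\Phi(W^m)\le ch$ for large $m$, with a bounded $c$. For large $m$, a subspace of $W^m$ of codimension at most $h/(2(n+2))$ contains $sW$ for some non-zero $s\in W^{m-1}$, so it is birational.

Put $\mu=3(n+2)c$. Starting with $W^m$, replace $V$ by $V_x$ as long as there is a point at which $\Phi$ drops by more than $\mu$. This stops after at most $h/(3(n+2))$ steps.
\end{proof}

\subsection{Generic lines}
A generic curve section of $\Nr_M(X_V)$ is regular, but it need not be smooth. The following lemma bounds the extension which repairs this.

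\begin{lem}\label{epplem}
Let $Y\to\bfP^n$ be finite and separable with $Y$ normal. Let $E\subset Y$ be a prime divisor at whose generic point the extension of strict henselizations has degree at most $\nu$. Let $\ell$ be the generic line, defined over the function field $\kappa$ of the Grassmannian. Then there is a power $q$ of $p$, bounded in terms of $\nu$, such that the points over $E$ of the normalization of $(Y\times_{\bfP^n}\ell)\otimes_\kappa\kappa^{1/q}$ are separable over $\kappa^{1/q}$.
\end{lem}
\begin{proof}
Let $\calK$ be the fraction field of the completed strict henselization of $\bfP^n$ at the image of $E$. Let $\calM/\calK$ be the Galois closure of the extension given by $E$. Its group $G$ has order $\nu'\le\nu!$.

Write $\ell$ as $x_i=a_i+b_ix_n$ for $i<n$. Its function field is $k(a,b,x_n)=k(x,b)$, and $\ell$ is transversal to the image of $E$. So we get an embedding $\calK\subset\kappa^{\rm sep}((s))$, with $s=x_n-{\rm const}$, of ramification index one and with separable residue extension. For $\calK\subset\calM'\subset\calM$ put $\calM'_q=\calM'\cdot\kappa_q((s))$, where $\kappa_q=(\kappa^{\rm sep})^{1/q}$. For $q=\infty$ we get a totally ramified extension with group $G$. Refine its lower ramification filtration to a series with steps of prime order.

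Let $\calM''/\calM'$ be one of these steps, and assume that $\calM'_q=\kappa_q((t))$. We claim that $\calM''_q$ also has residue field $\kappa_q$, after $q$ is multiplied by a factor bounded in terms of $\nu$. This will prove the lemma. The claim is clear for a tame step. For a wild step $p\le\nu'$, so we may assume that $q>1$. Let $j\ge1$ be the ramification break of the step over $\kappa_\infty$, and let $d$ be the $t$-order of $ds/dt$. The choice of the series gives $d\le(\nu'-1)(j+1)$.

Choose an Artin--Schreier equation $T^p-T=\varphi$ for $\calM''_q$ with $\varphi\in t^{-1}\kappa_q[t^{-1}]$, such that no non-zero term of $\varphi$ is a $p$-th power. Then $j$ is the largest prime to $p$ part of an exponent in $\varphi$. Let $e$ be the pole order of $\varphi$. If $p\nmid e$ we are done, so assume that $p\,|\,e$. Then the leading coefficient $c$ is not a $p$-th power.

Consider the derivations $\xi=\partial/\partial x_n$ and $D_i=\partial/\partial b_i-x_n\partial/\partial a_i$ in the coordinates $(a,b,x_n)$. They act on $\calM'_1$, and $[D_i,\xi]=\partial/\partial a_i$. The derivation $\xi$ raises pole orders in $t$ by at most $d+1$. The derivation $D_i$ kills $\calM'$ and does not raise pole orders.

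The element $\psi=\varphi^q\in\calM'_1$ defines the extension $\calM''_1$. So $\psi=\psi_0+h^p-h$, where $\psi_0\in\calM'$ defines $\calM''$ and has the least possible pole order. This order stays minimal over $\calM'_1$, hence $h$ has pole order at most $qe/p$. The same is then true for $D_i\psi=-D_ih$. Since $\xi\psi=0$, we have $\partial\psi/\partial a_i=-\xi D_i\psi$. So all $\partial\psi/\partial a_i$ and $\partial\psi/\partial b_i$ have pole order at most $qe/p+d+1$.

Taking $q$-th roots, we see that the derivatives of $\varphi$ with respect to $a_i^{1/q}$ and $b_i^{1/q}$ have pole order at most $e/p+d+1$. Also, $\xi\varphi$ has pole order at most $j+d+1$. Take a derivation of $\kappa_q$ with $c\mapsto1$ and extend it continuously by $t\mapsto0$. It is an integral combination of these partial derivatives, and it takes $\varphi$ to an element of pole order $e$. Therefore
$$e\le2(j+d+1)\le4\nu'j.$$

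Now multiply $q$ by the least power $q'$ of $p$ exceeding $4\nu'$. By extracting $p$-th roots we can replace each term of $\varphi$ by one whose order is prime to $p$ or is at most $e/q'<j$. The new pole order is at most $j$, hence equal to $j$. So the step is totally ramified.
\end{proof}

\subsection{The fibration}

\begin{prop}\label{fibprop}
There are a transcendence basis $b_1,\dots,b_{n-1},u$ of $K$ and a bounded power $q$ of $p$ such that, for $F=k(b^{1/q})$, the fields $KF$ and $MF$ are function fields of smooth projective $F$-curves and one of the following holds.

(a) $F$ is trivially valued and the residue field of $MF$ is separable over $F$.

(b) $F$ is non-trivially valued and $|u|<1$. Let $O$ be the henselization of $F^\circ$, and let $S$ be the henselization of $O[u]$ at the center. Let $\calB_K$ be the local factor, given by the valuation, of the normalization of $S$ in $KF$. Let $\calB_M$ be the normalization of $\calB_K$ in $M$, a semilocal ring. Then $\calB_K$ and $\calB_M$ are free of bounded rank over $S$, and their closed fibers over $O$ are geometrically reduced with bounded geometric $\delta$-invariants. The set of zeros and poles of the $f_i$ on their generic fibers has bounded degree.
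\end{prop}
\begin{proof}
For $n=1$ case (a) holds. Let $n\ge2$, let $V$ be as in Lemma \ref{alblem}, and let $Z\subset X_V$ be the closure of the center. Choose general $s_0,\dots,s_n\in V$, and put $b_i=s_i/s_0$ and $u=s_n/s_0$. We get a finite separable morphism $X_V\to\bfP^n$, followed by the projection to $\bfP^{n-1}$ from a general point.

Step 1. {\it Smoothness.} Consider the prime divisors of $\Nr_M(X_V)$ which are ramified over $X_V$ or lie over $Z$ or over the singular locus of $X_V$. Their local degrees over $\bfP^n$ are at most $\mu N$, so Lemma \ref{epplem} applies to them and to their images in $\Nr_K(X_V)$. At all other points the generic curve section is smooth by Bertini's theorem. The resulting smooth curves and separable points spread out over a dense open subset of the $q$-th root of the Grassmannian. Hence the same conclusions hold for the generic line through a general point. If $Z$ is a divisor, it dominates $\bfP^{n-1}$ and we are in case (a).

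Step 2. {\it The fiber through the center.} Otherwise $Z$ maps birationally onto a proper subvariety of $\bfP^{n-1}$. So we can achieve $|u|<1$ by subtracting an element of $k(b)$. Given a closed point $x\in Z$, for general $s_i$ the fiber through $x$ is cut out by general elements of $V_x$. This fiber and its preimage in $\Nr_M(X_V)$ are irreducible and generically \'etale over the line, and their geometric genera are at least $g_K(V)-\mu$ and $g_M(V)-\mu$. Moreover, $X_V\to\bfP^n$ and $\Delta_V\to\bfP^{n-1}$ have local degrees at most $\mu$ at $x$.

These conditions are constructible on $Z\times V^{n+1}$. So for general $s_i$ they hold at the geometric generic point of $Z$. This bounds the ranks and the degree of the set of zeros and poles.

Step 3. {\it Freeness.} Let $\calB$ be one of the two rings, let $\mathfrak m\subset O$ be the maximal ideal and $0\ne\pi\in\mathfrak m$. By Step 2, $\calB[1/D]$ is finite \'etale over $S[1/D]$ for some $D\in S\setminus\mathfrak mS$. We have $S=S[1/D]\cap S[1/\pi]$, hence $\calB=\calB[1/D]\cap\calB[1/\pi]$ by considering characteristic polynomials. So $\calB/\mathfrak m\calB$ embeds in $\calB[1/D]/\mathfrak m$. It is therefore geometrically reduced, and finite free over the discrete valuation ring $S/\mathfrak mS$.

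Lift a basis to elements $e_i\in\calB$. For $b\in\calB$ we have $D'b=\sum r_ie_i$ with $r_i\in S$ and a Weierstrass polynomial $D'$. After subtracting from $b$ an $S$-combination of the $e_i$, we may assume that the $r_i$ are polynomials of degree less than $\deg D'$. Suppose that they are not all zero, and divide by their largest coefficient. The new $b$ lies in $\calB[1/D']\cap\calB[1/\pi]=\calB$, and reduction modulo $\mathfrak m$ gives a contradiction. So the $e_i$ form a basis.

Step 4. {\it The $\delta$-invariant.} The discriminant of $\calB/S$ has the same number of zeros on the generic and on the closed fiber. The generic fiber is smooth. So $2\delta$ equals the degree of the different of the geometric generic fiber minus that of the normalized geometric closed fiber. The same argument applies over $\ol F^\circ$ at each closed point of the special line. Summing these non-negative numbers and using the Riemann--Hurwitz formula, we see that $\delta$ is at most the drop of the geometric genus. Thus $\delta\le\mu$.
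\end{proof}

\section{Relative charts on curves}\label{curvesec}
Keep the notation of Proposition \ref{fibprop}. Assume in addition that $A_0=k[f_1,\dots,f_l]$ defines an affine model of $K^\circ$, and that $\Nr_M(A_0)$ is \'etale over $A_0[1/f_1]$. For a finite normal extension $F'/F$ with maximal purely inseparable subextension $F^\flat$, put $L'=KF^\flat$, $M'=MF'$ and $O'=(F'^\circ)^\sh$. Then $M'/L'$ is Galois.

\subsection{Relative charts}
For $y$ transcendental over $F$ define
$$B=B(y)=O'\big[ay^i:\ a\in F',\ i\in\bfZ,\ |ay^i|\le1\big]^\sh.$$
Monomials are now the non-zero elements $ay^i$ times units, and $J$ is defined as before. The ring $B_J$ is a valuation ring. Its valuation $\|\ \|$ extends the Gauss norm of radius $|y|$.

If $J$ is maximal, then $B=B_J$. Otherwise we say that $B$ is {\em of disc type}. In this case there is $y_0\in\ol F$ such that $z=y/y_0-1$ satisfies $|z|<1$, and $\ol B=\ol F^\circ[z]^\sh$ is integral over $B$. We view its elements as functions on the open unit disc $\bfD$ of $\ol F$. An element of $\Frac(B)$ without zeros and poles on $\bfD$ is a monomial. An element $b\in B$ is divisible by $a\in O'$ if $\|b\|\le|a|$.

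\begin{lem}\label{rellem}
Assume that $u\in B$, $M'\subset\Frac(B)$ and $y\in M'\cdot\Frac((B\cap L')^\sh)$. Then $B$ is an $M'/L'$-ring. If $B$ is of disc type, there is $s\in B\cap L'$ with non-constant reduction modulo $J$.
\end{lem}
\begin{proof}
Only the disc type needs an argument. Choose a non-zero $h\in F[u]$ with a zero in $\bfD$, and choose $e>0$ and $c\in F$ so that $s=h^e/c$ satisfies $\|s\|=1$. The reduction of $s$ is non-constant, so $\ol B$ is finite over $\ol F^\circ[s]^\sh$. Now apply Lemma \ref{ringlem}.
\end{proof}

The aim of this section is the following result.

\begin{prop}\label{curveprop}
There are a normal extension $F'/F$ of bounded degree, an element $y$ and a bounded integer $c$ such that $B=B(y)$ is an $M'/L'$-ring, the $f_i$ are monomials, and each $g\in G(B)$ satisfies:

(i) $g(y)/y\in k^\times(1+J)$;

(ii) if the order of $g$ is a power of $p$, then $\phi=g(y)/y-1$ is a monomial, or $\phi^c\in(g(a)/a-1)B$ for some $a\in F'^\times$.
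\end{prop}

If $B$ is a valuation ring then (i) and (ii) are automatic: non-zero elements are monomials, and the residue of $g(y)/y$ is a character of $G(B)$. So in case (a) we take $F'=F$ and a uniformizer $y$ of $MF$. From now on we assume that (b) holds.

\subsection{A bounded extension of the base}\label{basesec}

\begin{lem}\label{planelem}
Let $\calB$ be $\calB_K$ or $\calB_M$. There are $x_1$ in the radical of $\calB$ and $x_2\in\calB$ such that $\calB$ is finite over $O[x_1]^h$, the element $x_2$ generates its total ring of fractions over $\Frac(O[x_1]^h)$, and $x_1,x_2$ satisfy a non-zero polynomial of bounded degree over $O$.
\end{lem}
\begin{proof}
Let $\tau_i$ be parameters on the branches of the geometric closed fiber. Choose $e\in\{2\delta+1,2\delta+2\}$ prime to $p$. The elements $(\tau_i^e)_i$ and $(c_i\tau_i^{e+1})_i$, with general constants $c_i$, lie in the conductor. The orders of the first one and of its differential are bounded, and so is the colength of the complete subalgebra which the two generate. These bounds are open conditions and the residue field of $O$ is infinite. So they also hold for a pair of elements of the closed fiber itself, the first one in the radical.

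Lift this pair to $x_1,x_2\in\calB$. Then $\calB$ is free of bounded rank over $O[x_1]^h$. The characteristic polynomial of $x_2$ has discriminant equal, up to a unit, to a Weierstrass polynomial $D(x_1)$ of bounded degree. Replace its coefficients by their remainders modulo $x_1D^2$. By Hensel's lemma the new polynomial has a root in $\calB$ congruent to $x_2$ modulo $x_1D$. The discriminant of this root is again $D$ times a unit, and we take it as $x_2$.
\end{proof}

Let $E_K$ and $E_M$ be the resulting curves over $F^h=\Frac(O)$, with function fields $F^h(x_1,x_2)\subset\ol K$. They are birational to plane curves of bounded degree. Let $E$ be one of them, and mark on it a set of points of bounded total degree which contains $x_1^{-1}\{0,1,\infty\}$. Over an extension of $F^h$ of bounded degree, the marked points are rational and the components of the normalized curve are smooth and have stable reduction, cf. \cite[2.24]{dJ}. By Krasner's lemma this extension lies in $F'F^h$ for a normal extension $F'/F$ of bounded degree. This step is the main reason for assuming height one.

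Consider the center of the valuation on the stable marked model over $O'$, and choose $y$ as follows.
\begin{itemize}
\item[(I)] At a smooth unmarked point, closed or not, $y$ is an invertible \'etale coordinate.
\item[(II)] At a marked point, $y$ is a local equation of the marking. At a node, $y$ is one of the coordinates in an \'etale-local equation $z_1z_2=\pi$.
\end{itemize}
The ring $B(y)$ contains the local ring of the center, and $x_1$ is a non-invertible monomial. Hence $B(y)$ contains $O[x_1]^h$ and the image of $\calB$. The local ring of the center is integral over $(B\cap L')^\sh$ by the proof of Lemma \ref{rellem}, so its strict henselization lies in $(B\cap L')_{M'}$. Thus that lemma applies (with $K$ in place of $M$ when $E=E_K$).

We apply this first to $E_K$. Here $y=y_K$ can be chosen to be a rational function of bounded degree, defined over a bounded extension of $F^h$. Indeed, take a general ratio $w$ of sections of the third power of the log canonical bundle. At a smooth point $w$ will do, and at a marked point we subtract its value there. At a node $w=a+e_1z_1+e_2z_2$ with a constant $a$ and units $e_i$. After a bounded extension we can mark one more point, with $|z_1|=|z_2|$. If the center is still a node, then $w$ minus its value at the new point is a unit times one of the $z_i$, so it is a coordinate of that node.

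Consider the non-zero differences $\Psi$ between $y_K$ and its conjugates over the function field of $E_K$. Their number and their degrees are bounded. On $E_M$ we mark the zeros and poles, in the generic fiber of $\calB_M$, of the $f_i$, of $y_K$ and of these differences. We obtain a larger $F'$, still of bounded degree, and an $M'/L'$-ring $B(y)$ in which all these functions are monomials. In particular, $B(y_K)\subset B(y)$.

We call this ring {\em admissible}. If an admissible ring of disc type has the form $O'[y']^\sh$ with $|y'|<1$, then we call $B(y')$ admissible too, and count it under (II). It is again an $M'/L'$-ring by Lemma \ref{rellem}.

\subsection{The action of inertia}

\begin{lem}\label{wildlem}
Condition (ii) of Proposition \ref{curveprop} holds for any admissible $B$, with $c=N[M':L']$.
\end{lem}
\begin{proof}
We may assume that $B$ is of disc type, and then so is $B(y_K)$. Let $g$ have order $\nu>1$, a power of $p$. It acts on $B(y_K)$ as well. We normalize absolute values of $y_K$ and of related functions so that $\|y_K\|=1$.

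Step 1. {\it The function $y_K$ on $\bfD$.} It maps $\bfD$ onto an open disc of some radius $\rho\le1$. There is $\alpha\in\Frac(O')$ with $\|y_K-\alpha\|=\rho$. In case (I) take the value of $y_K$ at a rational point with smooth unmarked reduction on the same component. In case (II) take a close approximation of the constant term of the Laurent expansion of $y_K$ in $y$. In both cases $y_K-\alpha$, rescaled to norm one, has non-constant reduction, which gives the equality.

Let $\Gamma\subset\Gal(M\ol F/K\ol F)$ be the inertia group of $\ol B$. Two points of $\bfD$ have the same image in the curve of $K\ol F$ exactly when they are $\Gamma$-conjugate. The $f_i$ have no zeros or poles on $\bfD$, so this map is \'etale and $\Gamma$ acts freely. Also, $y_K$ is a coordinate on the disc of $B(y_K)$. Hence
\begin{equation}\label{facteq}
y_K(z')-y_K(z)=\rho'\cdot({\rm unit})\cdot\prod_{\gamma\in\Gamma}(z'-\gamma z),\qquad \rho'\in\ol F,\quad |\rho'|=\rho.
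\end{equation}

Step 2. {\it Linearization of $g$.} The unit $g(y)/y$ has residue $1$. So there is an $\ol F^\circ$-linear local endomorphism $\sigma$ of $\ol B$ with $\sigma(y)=g(y)$, and it preserves $B$. On $B$ it agrees with $g$ modulo the ideal generated by all $g(a)/a-1$ with $a\in F'^\times$, since this is so on the elements $ay^i$ and on $O'$. This ideal is proper because $g$ lies in the wild inertia group of $F'$. Define $\sigma_K$ for $B(y_K)$ in the same way.

Put $\Psi=g(y_K)-y_K$. We can choose $a$ so that $\epsilon=|g(a)/a-1|<1$ satisfies
$$\|(\sigma-g)(y_K-\alpha)\|\le\epsilon\rho,\qquad|g\alpha-\alpha|\le\epsilon,$$
and so that $\sigma_K^\nu$ is the identity modulo $g(a)/a-1$. Write $O(t)$ for a function of norm at most $t$ on $\bfD$. By (\ref{facteq}), the product $\Pi=\prod_\gamma(\sigma z-\gamma z)$ satisfies
\begin{equation}\label{pieq}
({\rm unit})\cdot\Pi=\frac{\Psi-(g\alpha-\alpha)}{\rho'}+O(\epsilon).
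\end{equation}

Step 3. {\it Either $\Pi$ has no zeros on $\bfD$, or $\|\Pi\|\le\epsilon^{1/\nu}$.} By the choice of the marking, $|\Psi|$ is constant on $\bfD$. If it exceeds $\epsilon$, then $\Pi$ has no zeros by (\ref{pieq}). Assume that it does not. If $\rho\ge\epsilon^{1/2}$, then $\|\Pi\|\le\epsilon^{1/2}$.

Let $\rho<\epsilon^{1/2}$. View $\Psi$ as a function of $y_K$ on the disc of $B(y_K)$, where it is bounded by $1$, and let $\beta$ be a point in the image of $\bfD$. Then $\beta$ is fixed by $\sigma_K$ up to $\epsilon$. The chain rule for $\sigma_K^\nu$ gives $|(1+\Psi'(\beta))^\nu-1|\le\epsilon$, that is, $|\Psi'(\beta)|\le\epsilon^{1/\nu}$. So on $\bfD$ we have
$$\Psi=\Psi(\beta)+O(\rho\epsilon^{1/\nu})+O(\rho^2).$$
The right hand side of (\ref{pieq}) is therefore a constant plus $O(\epsilon^{1/\nu})$, and the claim follows.

Step 4. {\it Conclusion.} Note that $\phi$ is a unit times $\sigma z-z$. If $\Pi$ has no zeros, then $\phi$ is a monomial. Otherwise
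$$\sigma z-z=(\gamma z-z)+O(\epsilon^{1/\nu N})$$
for some $\gamma\in\Gamma$. The function $\gamma z-z$ vanishes identically or nowhere. Hence $\phi$ has no zeros, or $\|\phi\|^{\nu N}\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curveprop}]
It remains to achieve (i). Let $B$ be admissible of disc type, and put $H=G(B)$. By Lemma \ref{wildlem}, an element of $p$-power order satisfies $g(y)/y\in1+J$, so it lies in the wild inertia group of $\|\ \|$. Thus $H$ has a normal Sylow $p$-subgroup $P$, and $H=P\rtimes T$ with $T$ of order prime to $p$. If $T$ acts trivially on $B/J$, then $g(y)/y$ modulo $J$ is a character of $H$, and (i) holds. Assume that some $g\in T$ acts non-trivially.

We claim that $B$ is then smooth over $O'$, possibly after one initial bounded enlargement of $F'$. This is clear in case (I). In case (II), $\|\ \|$ is a Gauss point of an annulus. Its residue field is a rational function field in $\xi=y^m/a$, where $m$ is the order of $|y|$ modulo $|F'^\times|$. Now $g$ acts on this field by a non-trivial M\"obius transformation fixing a point other than $0$ and $\infty$. So $g(\xi)/\xi$ has degree one or two. It is a constant times an $m$-th power, hence $m\le2$.

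For the first admissible ring we achieve $m=1$ by enlarging $F'$ to contain $\sqrt a$, and we restart with this $F'$. For the later ones, $g$ preserves the preceding disc and so fixes $\xi=\infty$. Then the degree is one and $m=1$. This proves the claim.

An isolated fixed point of an automorphism of order prime to $p$ on a smooth curve is separable. So $B=O'[y']^\sh$ with $|y'|<1$. By averaging we can make $y'$ an eigenvector of $T$ with eigenvalues in $k^\times$. Pass to the admissible ring $B(y')$. If it is a valuation ring, we are done. If its group is still $H$, then (i) holds for $T$ by construction and for $P$ by Lemma \ref{wildlem}. Otherwise the group has decreased, and we repeat the argument.
\end{proof}

\section{Uniformization}\label{proofsec}

\subsection{Induction on dimension}

\begin{theor}\label{chartth}
Let $M/K$ be Galois of degree at most $N$, let $\Sigma\subset M^\times$ be finite and $\lambda\ge2$. Then there are a purely inseparable extension $L/K$, a Galois extension $M''/L$ containing $M$, and a $\lambda$-separated chart of $M''/L$ in which the elements of $\Sigma$ are monomials. The degree $[M'':L]$ is bounded in terms of $n$ and $N$, and $[L:K]$ is bounded in terms of $n$, $N$ and $\lambda$.
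\end{theor}
\begin{proof}
If the valuation is trivial, a separating transcendence basis is a chart with trivial group. Otherwise we use induction on $n$.

Step 1. {\it The curve.} Choose $f_1,\dots,f_l$ as in \S\ref{curvesec}, so that each element of $\Sigma$ is a ratio of divisors of $f_1$ in $\Nr_M(A_0)$. It suffices to make the $f_i$ monomials. Let $F'$, $y$ and $B$ be given by Proposition \ref{curveprop}, and put $H=G(B)$. Choose a finitely generated normal algebra $A\subset B\cap L'$ with fraction field $L'$, such that $G_A=H$ and $y\in\Frac(A_{M'})$.

Choose also one element of $L'$ as follows. If $B$ is of disc type, take the $s$ of Lemma \ref{rellem}. If $B$ is a valuation ring and $|y|\in|\ol F^\times|$, take $s\in K^\circ$ which is residually transcendental over $F$. Otherwise take $t\in K^\times$ with $|t|\notin|\ol F^\times|$.

Step 2. {\it The base.} Any element of $B$ lies in the strict henselization of a normal finitely generated subalgebra of $F'^\circ[ay^i]$. Hence there is a finite set $\Sigma'\subset F'^\times$ with the following property. Suppose that $y'$ is a transcendence basis of $\ol F$, that $F'\subset\Frac(R(y'))$ and that $\Sigma'$ consists of monomials of $R(y')$. Then $R=R(y',y)$ contains $A$ and $s$, its fraction field contains $M'$, the $f_i$ and $t$ are monomials of $R$, and the relations (i) and (ii) of Proposition \ref{curveprop} hold in $R$. We include in $\Sigma'$ the elements $a$ from (ii). If $|y|\in|\ol F^\times|$, we also include an element whose absolute value is a positive power of $|y|$.

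Apply the induction hypothesis to $F'/F^\flat$, $\Sigma'$ and $\lambda$. We get a $\lambda$-separated chart $y'$ of an extension $F''/L_0$, with a group $G'$. For a power $q$ of $p$, set
$$L=KL_0^{1/q},\qquad M''=MF''^{1/q},\qquad R=R(y'^{1/q},y).$$
The $L_0$-parameters of $R(y')$, together with $s$ or $t$, are $L$-parameters of $R$. Indeed, in the cases where $s$ is used, $R/J$ is a strict henselization of a one-dimensional torus bundle over the corresponding quotient of $R(y'^{1/q})$, and $s$ is non-constant on the fiber through the center. In the remaining case the two quotients coincide. By Lemmas \ref{parlem} and \ref{ringlem}, $(y'^{1/q},y)$ is a chart of $M''/L$. Its group embeds in $H\times G'$ compatibly with the actions, so Definition \ref{sepdef}(i) holds.

Step 3. {\it The choice of $q$.} If $p$ does not divide the bounded number $|H\times G'|$, take $q=1$. Otherwise $p$ is bounded. Let $(g,g')\ne1$ be an element of $p$-power order of $G(R)$, and put $\phi=g(y)/y-1$.

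If $g'=1$, then $g$ is trivial on $F'$ and $\phi\ne0$. So $\phi$ is a monomial, and Definition \ref{sepdef}(ii) holds. Assume that $g'\neq1$, and let $\eta=\phi_i(g')\in R(y')$, where $i$ is the index of $g'$. The $i$-th coordinate of the new chart contributes the monomial $\eta^{1/q}$, and the other base coordinates contribute multiples of $\eta^{\lambda/q}$.

If $\phi^c\in(g(a)/a-1)R$, then $\phi^c\in\eta R$ because $a$ is a monomial of $R(y')$. So $\phi\in\eta^{\lambda/q}R$ as soon as $q\ge c\lambda$. If instead $\phi$ is a monomial, then Definition \ref{sepdef}(ii) holds unless
$$\lambda^{-1}<q\,\frac{\log|\phi|}{\log|\eta|}<\lambda.$$
The numbers $|\phi|$ and $|\eta|$ do not depend on $q$. So each element of $H\times G'$ excludes at most $2\log_2\lambda+1$ values of $q$. Hence some $q\ge c\lambda$, bounded in terms of $n$, $N$ and $\lambda$, works for all elements.

Finally, $[M'':L]\le N[F'':L_0]$ and $[L:K]\le[L_0^{1/q}:k(b)]$ are bounded as claimed.
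\end{proof}

\subsection{Proof of Theorem \ref{simulth}}
All extensions of $K^\circ$ to a normal extension are conjugate. So we can embed the valued fields $K_i$ in one normal extension $M\subset\ol K$ of degree at most $N$. It suffices to find a normal affine model $\Spec(A)$ of $L^\circ$ which dominates $X$ and has the required normalizations, since it is then the normalization of $X'=\Spec(A\cap K)$. In particular, we may replace $K$ by its purely inseparable closure in $M$ and assume that $M/K$ is Galois.

Let $N''$ be the bound on $[M'':L]$ in Theorem \ref{chartth}. Apply that theorem with $\lambda=4N''^2$, and with $\Sigma$ consisting of $f$ and non-zero generators of the algebra of $X$. By Proposition \ref{quotprop} we have $(R\cap L)_{LK_i}=R(y^{(i)})$, where the exponents of $y^{(i)}$ span a sublattice $\Lambda_i\subset\bfZ^n$ of finite index.

Choose a large cone $Q_1\cong\bfN^r\times\bfZ^{n-r}$ for $y^{(1)}$. Let $Q$ be its saturation in $\bfZ^n$, and put $Q_i=Q\cap\Lambda_i$. Let $t'$ be as in Lemma \ref{parlem}, and let $A=\Nr_L(k[t',s])$. The local ring of $A$ at the center is $R_Q\cap L$, and these rings exhaust $R\cap L$. So for large $Q$ the ring $A_{LK_i}$ contains the monoid algebra of $Q_i$, and hence it contains $R_{Q_i}(y^{(i)})$. Conversely, for large $Q$ the latter ring contains $t'$ and $s$, and its fraction field contains $LK_i$. Therefore
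$$A_{LK_i}=R_{Q_i}(y^{(i)}).$$

This ring is simplicial toric with boundary $t'_1\cdots t'_r=0$, and it is regular for $i=1$. For large $Q$ the elements of $\Sigma$ lie in $R_Q\cap L$ and vanish only on the boundary. It remains to replace $\Spec(A)$ by a small affine neighborhood of the center, and to define $D'$ by a power of $t'_1\cdots t'_r$ lying in $K$. \qed

\subsection{Induction on height}\label{heightsec}
We prove Theorem \ref{heightth} by induction on $n$. The argument is the standard one, cf. \cite{NS} and \cite{Tem3}. By Theorem \ref{simulth} we may assume that the height exceeds one.

Apply that theorem with $N=1$ to the coarsening of height one. We get a purely inseparable extension $L_1/K$ of bounded degree and a regular local ring $R$ of a model of $L_1$ refining $X$, dominated by the coarsening. The given valuation induces a valuation on the residue field $\kappa$ of $R$. An element of $R$ lies in $L_1^\circ$ if and only if its residue lies in $\kappa^\circ$. After replacing some generators by their inverses, we see that $R$ is a localization of a finitely generated algebra $A\subset L_1^\circ$ containing the algebra of $X$.

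The transcendence degree of $\kappa$ is less than $n$. By induction there are a purely inseparable extension $\kappa'/\kappa$ of degree at most $C(n-1)$ and an affine model $\Spec(\ol A)$ of $\kappa'^\circ$ which is regular at the center, with $\ol A$ containing the image of $A$. Write $\kappa'/\kappa$ as a tower of $p$-th root extractions and lift these one by one. This gives a regular local ring $R'\supset R$ with residue field $\kappa'$ and with the same regular parameters $x_1,\dots,x_e$. Its fraction field $L$ is purely inseparable of degree $[\kappa':\kappa]$ over $L_1$.

Let $A'\subset R'\cap L^\circ$ be a finitely generated algebra which contains $A$ and the $x_i$, maps onto $\ol A$ with kernel $\mathfrak p$, and satisfies $A'_{\mathfrak p}=R'$. Choose $c\in A'\setminus\mathfrak p$ with $c\mathfrak p\subset(x_1,\dots,x_e)A'$, and set
$$A''=A'[x_1/c,\dots,x_e/c]\subset L^\circ.$$
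The kernel of $A''\to\ol A$ has height $e$ and is generated by the $e$ elements $x_i/c$. Since $\ol A$ is regular at the center, so is $A''$. Thus $X'=\Spec(\Nr_L(A'')\cap K)$ is as required. \qed

\end{document}
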